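# The homomorphism conjecture for the moduli space of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tautological projection $CH^*(\mathcal A_g)\to R^*(\mathcal A_g)$ is a ring homomorphism, for every $g$ and in every characteristic. This follows from a stronger statement: on a smooth projective toroidal compactification, the product of $\lambda_g$ with any cohomology class is tautological. We prove the same for all fibre powers of the universal abelian variety. As an application, Hodge generic subvarieties of $\mathcal A_g$ always meet if their codimensions add up to at most $g(g-1)/2$.

## 1. Introduction

Chow groups have rational coefficients. Put $m=g(g-1)/2$. Let $\mathbb E$ be the Hodge bundle on the moduli stack $\mathcal A_g$ of principally polarized abelian varieties, and let $\lambda_i=c_i(\mathbb E)$. Van der Geer [vdG] showed that the ring generated by the $\lambda_i$ is governed by the relation

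$$c(\mathbb E)\,c(\mathbb E^\vee)=1. \tag{1}$$

The quotient $R_g$ of $\mathbb Q[\lambda_1,\dots,\lambda_g]$ by this relation is the cohomology ring of the Lagrangian Grassmannian $LG_g$. It is also the tautological ring of a toroidal compactification $\overline{\mathcal A}_g$ [vdG, EV]. The tautological ring of $\mathcal A_g$ is $R^*(\mathcal A_g)=R_g/(\lambda_g)=R_{g-1}$.

In characteristic $p$, van der Geer represented a multiple of $\lambda_g$ by a complete subvariety of $\mathcal A_g$, so $\lambda_g$ vanishes on the boundary. Canning, Molcho, Oprea and Pandharipande [CMOP] proved this vanishing in general. Hence

$$\epsilon(\alpha)=\int_{\overline{\mathcal A}_g}\overline\alpha\,\lambda_g,\qquad \alpha\in CH^*(\mathcal A_g),$$

does not depend on the extension $\overline\alpha$ or on the compactification. The pairing $\epsilon(\alpha\beta)$ is perfect on $R^*(\mathcal A_g)$. They define the *tautological projection* $\operatorname{taut}(\alpha)\in R^*(\mathcal A_g)$ by

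$$\epsilon(\operatorname{taut}(\alpha)\,\delta)=\epsilon(\alpha\delta)\qquad\text{for all }\delta\in R^*(\mathcal A_g).$$

### Previous results

Iribar López [IL] asked when

$$\operatorname{taut}(\alpha\beta)=\operatorname{taut}(\alpha)\operatorname{taut}(\beta). \tag{2}$$

The *homomorphism conjecture* of Canning, Drakengren, Feusi, Holmes, Iribar López, Nesterov, Oprea, Pandharipande, Schmitt and Sun [CDF+] says that (2) always holds. It is immediate if one factor is tautological. The other known cases, as surveyed in [CDF+, §1], are the following. Here $[\mathcal J_g]$ is the Torelli cycle.

* Both classes are supported on the locus of non-simple abelian varieties [IL].
* $\alpha=[\mathcal J_g]$ and $\beta$ is a Noether–Lefschetz cycle $[\mathrm{NL}_{g,d}]$ ([COP, IL] for $d=1$, and [ILPT] in general).
* $\alpha$ is arbitrary and $\beta$ is supported on the locus of abelian varieties with an elliptic isogeny factor (Feusi, Iribar López and Nesterov; see [CDF+]).
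* $\alpha=[\mathcal J_g]$, and $\beta=[\mathcal A_2\times\mathcal A_{g-2}]$ with $g\le 8$, or $\beta=[\mathcal A_3\times\mathcal A_3]$ with $g=6$ [CDF+].

### New results

**Theorem A.** *Over any algebraically closed field and for every $g\ge1$, the map $\operatorname{taut}\colon CH^*(\mathcal A_g)\to R^*(\mathcal A_g)$ is a homomorphism of $\mathbb Q$-algebras.*

More generally, let $\pi\colon\mathcal X^s\to\mathcal A_g$ be the $s$-th fibre power of the universal abelian variety, with $s\ge0$. Let $\theta_{aa}$ be the symmetric theta class on the $a$-th factor. For $a<b$, let $\theta_{ab}$ be the Poincaré class on the factors $a,b$. All are normalized to be trivial along the zero section. Let $R^*(\mathcal X^s)$ be the subring generated by the $\lambda_i$ and the $\theta_{ab}$. For $\gamma\in CH^*(\mathcal X^s)$ put $\epsilon(\gamma)=\epsilon(\pi_*\gamma)$.

**Theorem B.** *Over any algebraically closed field, for every $\alpha\in CH^*(\mathcal X^s)$ there is $t\in R^*(\mathcal X^s)$ such that*

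$$\epsilon(\alpha\beta)=\epsilon(t\beta)\qquad\text{for all }\beta\in CH^*(\mathcal X^s).$$

*Consequently, a class that is $\epsilon$-orthogonal to $R^*(\mathcal X^s)$ is $\epsilon$-orthogonal to all of $CH^*(\mathcal X^s)$, and such classes form an ideal.*

Both theorems come from a statement about all cohomology classes, algebraic or not. Work over $\mathbb C$ and fix $N\ge3$. Let $X$ be the connected moduli space with full level $N$ structure. Let $\overline X$ be a smooth projective toroidal compactification with normal crossings boundary. Put $Y=\mathcal X^s\times_{\mathcal A_g}X$, and let $\overline Y$ be any smooth projective compactification of $Y$ such that $\pi$ extends to a morphism $\overline Y\to\overline X$. Let $T\subset H^*(\overline Y,\mathbb Q)$ be the subring generated by the $\lambda_i$ and any chosen extensions of the $\theta_{ab}$.

**Theorem C.** $\ \lambda_g\cdot H^*(\overline Y,\mathbb Q)=\lambda_g\cdot T.$

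In particular, the ideal generated by $\lambda_g$ in $H^*(\overline X,\mathbb Q)$ has dimension $2^{g-1}$ at every level.

We give two applications. The first concerns curves of compact type.

**Corollary D.** *Let $\varphi\colon\mathcal M^{ct}_{g,n}\to\mathcal X^s$ be any morphism lifting the Torelli map, for example an Abel–Jacobi map. Let $\gamma\in CH^*(\mathcal X^s)$ be $\epsilon$-orthogonal to $R^*(\mathcal X^s)$. Then $\varphi^*\gamma$ pairs to zero with all of $CH^*(\mathcal M^{ct}_{g,n})$ under the $\lambda_g$-pairing.*

Thus $\varphi^*\gamma$ lies in the Gorenstein kernel of $R^*(\mathcal M^{ct}_{g,n})$ whenever it is tautological. Vanishing of this kind is conjectured in [CDF+] for classes built from product cycles.

For the second application, call an irreducible subvariety *Hodge generic* if it lies in no proper special subvariety.

**Theorem E.** *Let $Z_1,\dots,Z_r$ be closed irreducible Hodge generic subvarieties of $\mathcal A_{g,\mathbb C}$, or of $X$. If $\sum\operatorname{codim}Z_i\le g(g-1)/2$, then $Z_1\cap\dots\cap Z_r\neq\emptyset$.*

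*In particular, for $g\ge2$, every closed Hodge generic subvariety of $\mathcal A_{g,\mathbb C}$ of codimension at most $2g-3$ contains the Jacobian of a curve of compact type.*

Results on likely intersections, such as [ES], produce intersections after a suitable Hecke translation. Theorem E needs no translation.

### Method

We use two facts about differential forms.

The first is an analogue of relation (1) of [vdG]. Applied to a block of the curvature matrix, it shows that the Chern form of $\lambda_g$ annihilates certain extreme weight spaces (§3). By Vogan–Zuckerman theory, this form then annihilates every $L^2$ harmonic form coming from a nontrivial representation (§5).

The second is that $\lambda_g$ has a representative with compact support, like the $p$-rank zero locus in characteristic $p$ [vdG]. We construct a compactly supported form, which differs from the Chern form by the derivative of a bounded form (§4). This lets us compute $\epsilon$ with $L^2$ forms.

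The idea of modifying the connection near the boundary is due to Goresky and Pardon [GP]. Studying pure cohomology through intersection cohomology is standard; see [CPT] for the case of $\mathcal A_g$. We do not use Arthur's classification.

## 2. Notation

In §§2–5 we work over $\mathbb C$. Let $V=\mathbb Z^{2g}$ with its standard symplectic form $\psi$, and let $G=\mathrm{Sp}(V_{\mathbb R})$. The Siegel space $D=G/K$ parametrizes the compatible positive complex structures $J_x$ on $V_{\mathbb R}$. Here $K=U(g)$ is the stabilizer of a base point $o$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the complexified Cartan decomposition. We have $X=\Gamma\backslash D$, where $\Gamma$ is the principal congruence subgroup of level $N$.

All norms are taken in $G$-invariant metrics. The words *bounded*, $L^1$ and $L^2$ refer to these metrics. The metric on $X$ is complete.

The algebra $(\Lambda^\bullet\mathfrak p^*)^K$ of invariant forms on $D$ is the cohomology of the compact dual $LG_g$, namely $R_g\otimes\mathbb C$. Under this identification $\lambda_i$ is the $i$-th Chern form of the Hodge metric on $\mathbb E$. Write $\Omega_P$ for the invariant form attached to $P\in R_g$, and put

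$$e=\Omega_{\lambda_g}.$$

## 3. A pointwise vanishing

An element $\xi\in i\operatorname{Lie}(K)$ acts semisimply, with real eigenvalues, on every finite-dimensional representation of $K$.

**Lemma 1.** *If $\xi\ne0$, then $e\wedge w=0$ for every $w$ in the lowest eigenspace of $\xi$ on the full exterior algebra $\Lambda^\bullet\mathfrak p^*$.*

*Proof.* Use the bounded model $D=\{Z=Z^t:1-\overline ZZ>0\}$, with $o=0$. In a holomorphic frame of $\mathbb E$, the Hodge metric has matrix $1-\overline ZZ$. Let $z=(z_{ij})$ be the symmetric matrix $dZ$ at $o$. The $z_{ij}$ and $\overline z_{ij}$ with $i\le j$ form a basis of $\mathfrak p^*$. Up to sign and transposition, the curvature at $o$ is the matrix product $z\overline z$. So $e$ is a constant multiple of $\det(z\overline z)$.

Since $e$ is $K$-invariant, we may assume that $\xi$ is diagonal. Then there are real numbers $\xi_1,\dots,\xi_g$, not all zero, such that $z_{ij}$ has weight $\xi_i+\xi_j$ and $\overline z_{ij}$ has weight $-\xi_i-\xi_j$.

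Every element $w$ of the lowest eigenspace is divisible by all the basis vectors of negative weight. The form $e$ has weight zero. So each of its monomials either contains a basis vector of negative weight, in which case it kills $w$, or contains only basis vectors of weight zero. It therefore suffices to prove

$$\det(z_0\overline z_0)=0,$$

where $z_0$ is obtained from $z$ by setting $z_{ij}=0$ whenever $\xi_i+\xi_j\ne0$.

Choose $c>0$ such that $I=\{i:\xi_i=c\}$ and $J=\{j:\xi_j=-c\}$ are not both empty. The matrix $z_0$ is block diagonal with respect to $I\cup J$ and its complement. Its block on $I\cup J$ is

$$\begin{pmatrix}0&B\\ B^t&0\end{pmatrix},\qquad B=(z_{ij})_{i\in I,\,j\in J}.$$

Put $C=\overline B^{\,t}$. The entries anticommute, so the corresponding block of $z_0\overline z_0$ is $\operatorname{diag}(BC,\,-(CB)^t)$.

Anticommutativity also gives $\operatorname{tr}\big((BC)^r\big)=-\operatorname{tr}\big((CB)^r\big)$ for all $r\ge1$. Applying $\log\det=\operatorname{tr}\log$ over the commutative algebra of even forms, we get

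$$\det(1+tBC)\,\det(1+tCB)=1.$$

This is the analogue of (1) for the block. Since $|I|+|J|>0$, the coefficient of $t^{|I|+|J|}$ gives $\det(BC)\det(CB)=0$. Hence $\det(z_0\overline z_0)=0$. ∎

## 4. A compactly supported form for $\lambda_g$

**Proposition 2.** *There are smooth forms $e_c$ and $\eta$ on $X$ such that $e_c$ is closed and compactly supported, $\eta$ and $d\eta$ are bounded, and $e-e_c=d\eta$.*

*Proof.* Let $L=\mathbb E^\vee$, with its invariant Chern connection $\nabla$ and curvature $\Theta$. The fibre of $L$ at $x\in D$ is $(V_{\mathbb R},J_x)$, with norm $|v|_x^2=\psi(v,J_xv)$. Each $v\in V_{\mathbb R}$ thus defines a section $s_v$ of $L$ over $D$. We will change $\nabla$ so that the sections given by short lattice vectors become parallel.

*Step 1: a connection for each isotropic subspace.* Let $W\subset V_{\mathbb R}$ be isotropic. Then $W\cap J_xW=0$, because $\psi(w,J_xw)>0$ for $w\neq0$. So the sections $s_w$, for $w$ in a basis of $W$, are $\mathbb C$-linearly independent at every point. Define a one-form $A_W$ with values in $\operatorname{End}_{\mathbb C}L$ by

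$$A_Ws_w=-\nabla s_w\quad(w\in W),$$

and by $A_W=0$ on the orthogonal complement of the complex subbundle these sections span.

The construction is smooth and $G$-equivariant in the pair $(x,W)$. The group $G$ is transitive on $D$, and the Grassmannians of isotropic subspaces are compact. Hence $|A_W|$ and $|d^\nabla A_W|$ are bounded uniformly in $x$ and $W$.

*Step 2: averaging.* For $y\in D$, let $W(y)$ be the real span of $\{v\in V:|v|_y<1\}$. It is isotropic, since $\psi$ is integral on $V$ and $|\psi(v,w)|\le|v|_y|w|_y$. The function $W(y)$ is measurable and $\Gamma$-equivariant, and it takes finitely many values on each compact set.

Choose a smooth $G$-invariant kernel $\kappa(x,y)\ge0$, supported in $\operatorname{dist}(x,y)\le1$, with $\int_D\kappa(x,y)\,dy=1$. Put

$$A(x)=\int_D\kappa(x,y)\,A_{W(y)}(x)\,dy .$$

Then $A$ is smooth and $\Gamma$-invariant. Both $A$ and $d^\nabla A$ are bounded, by Step 1 and because $\int_D|d_x\kappa(x,y)|\,dy$ is independent of $x$. Define $e_c$ to be $(-1)^g$ times the top Chern form of $\nabla+A$.

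*Step 3: compact support.* By homogeneity there is $c>0$ such that $|v|_x<c$ and $\operatorname{dist}(x,y)\le1$ imply $|v|_y<1$. Let $v\in V$ be nonzero. If $|v|_x<c$, then $v\in W(y)$ for every $y$ with $\kappa(x,y)\ne0$. Hence

$$(\nabla+A)s_v=0\qquad\text{on the open set }\{x:|v|_x<c\}.$$

On this set the curvature kills a nowhere vanishing section, so its determinant is zero.

Therefore $e_c$ is supported on the set of $x$ such that $|v|_x\ge c$ for all nonzero $v\in V$. This set is compact modulo $\Gamma$, by Mahler's criterion.

*Step 4: transgression.* The curvature of $\nabla+tA$ is $\Theta_t=\Theta+t\,d^\nabla A+t^2A\wedge A$. It is bounded uniformly for $0\le t\le1$. The Chern–Weil transgression formula gives $e-e_c=d\eta$, where $\eta$ is a constant multiple of

$$\int_0^1\operatorname{Det}(A,\Theta_t,\dots,\Theta_t)\,dt$$

and $\operatorname{Det}$ is the polarized determinant. So $\eta$ is bounded, and so is $d\eta=e-e_c$. ∎

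**Corollary 3.**

(a) *The extension of $e_c$ by zero represents $\lambda_g\in H^{2g}(\overline X,\mathbb C)$.*

(b) *If $\omega$ is a smooth closed $L^1$ form on $X$, then $\int_X\omega\wedge e_c=\int_X\omega\wedge e$.*

(c) *If $Z\subset X$ is a closed subvariety with closure $\overline Z\subset\overline X$, and $Q\in R_g$, then $\int_{\overline Z}\lambda_gQ=\int_Z\Omega_{\lambda_gQ}$.*

*Proof.* We use two results of Mumford [Mu]. First, if a form and its derivative have Poincaré growth along a normal crossings divisor, then both are locally integrable, and $d$ commutes with passing to currents (Propositions 1.1 and 1.2). Second, the current defined by $e$ represents $\lambda_g$ on $\overline X$ (Theorems 1.4 and 3.1).

By the Schwarz lemma, a holomorphic map $(\Delta^*)^a\times\Delta^b\to X$ is Lipschitz for the Poincaré metric on the source. So bounded forms on $X$ pull back to forms of Poincaré growth. Thus $e-e_c=d\eta$ holds as currents on $\overline X$, which proves (a).

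For (b), the forms $\omega\wedge\eta$ and $d(\omega\wedge\eta)=\pm\,\omega\wedge d\eta$ are $L^1$. Stokes' theorem for complete manifolds [Ga] gives $\int_X\omega\wedge d\eta=0$.

For (c), the left side equals $\int_Ze_c\wedge\Omega_Q$ by (a). On a resolution of $\overline Z$ with normal crossings boundary, $\eta\wedge\Omega_Q$ and its derivative have Poincaré growth. Hence $\int_Zd\eta\wedge\Omega_Q=0$. ∎

## 5. Harmonic forms

Let $F$ be an irreducible finite-dimensional complex representation of $G$. We also write $F$ for the associated local system on $X$. Let $X^*$ be the Satake compactification. We use three published results.

**(Z) Zucker's conjecture** [Lo, SS]. There is an isomorphism $H^*_{(2)}(X,F)\cong IH^*(X^*,F)$ compatible with the maps to $H^*(X,F)$. In particular $L^2$ cohomology is finite-dimensional, and each of its classes is represented by an $L^2$ harmonic form. Such forms are smooth and closed.

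**(BG)** [BG], [BW, Ch. II]. The space of $F$-valued $L^2$ harmonic forms is a finite direct sum of spaces

$$(\Lambda^\bullet\mathfrak p^*\otimes F\otimes\Pi)^K.$$

Here each $\Pi$ is the space of $K$-finite vectors of an irreducible subrepresentation of $L^2(\Gamma\backslash G)$, and $H^*(\mathfrak g,K;\Pi\otimes F)\ne0$. The trivial representation, given by the constant functions, occurs only if $F$ is trivial.

**(VZ)** [VZ, Theorems 5.3 and 5.6]. Let $\Pi$ be irreducible and unitary, with $H^*(\mathfrak g,K;\Pi\otimes F)\ne0$. Then $\Pi\cong A_{\mathfrak q}(\chi)$, with the following properties.

* There is $\xi\in i\operatorname{Lie}(K)$ such that $\mathfrak q=\mathfrak l\oplus\mathfrak u$, where $\mathfrak l$ is the centralizer of $\xi$ and $\mathfrak u$ is the sum of the positive eigenspaces of $\operatorname{ad}\xi$. If $\xi=0$, then $\Pi$ is trivial.
* The algebra $\mathfrak l$ acts on $F/\mathfrak uF$ by the character $-\chi$.
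* Take a maximal torus whose complexified Lie algebra contains $\xi$, and a positive system for which $\xi$ is dominant. Then every $K$-type of $\Pi$ has highest weight $\chi+2\rho(\mathfrak u\cap\mathfrak p)+\sum n_\beta\beta$ with $n_\beta\ge0$. Here $\beta$ runs over the roots in $\mathfrak u\cap\mathfrak p$, and $2\rho(\mathfrak u\cap\mathfrak p)$ is their sum.

**Proposition 4.** *Let $F$ be any finite-dimensional representation of $G$. Every $F$-valued $L^2$ harmonic form $a$ on $X$ is a sum $a=a_0+a_1$ of $L^2$ harmonic forms with*

$$a_0\in(\Lambda^\bullet\mathfrak p^*)^K\otimes F^G,\qquad e\wedge a_1=0 .$$

*Proof.* We may assume that $F$ is irreducible. By (BG), it suffices to show that $e\wedge a=0$ when $a\in(\Lambda^\bullet\mathfrak p^*\otimes F\otimes\Pi)^K$ and $\Pi$ is nontrivial. Take $\xi\neq0$ and $\chi$ from (VZ), and put

$$\mu=\chi(\xi)+2\rho(\mathfrak u\cap\mathfrak p)(\xi).$$

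The lowest eigenvalue of $\xi$ on $F$ is $-\chi(\xi)$, because the lowest eigenspace injects into $F/\mathfrak uF$. The lowest eigenvalue on $\Lambda^\bullet\mathfrak p^*$ is $-2\rho(\mathfrak u\cap\mathfrak p)(\xi)$. So the lowest eigenvalue on $\Lambda^\bullet\mathfrak p^*\otimes F$ is $-\mu$. Its eigenspace is the tensor product of the two lowest eigenspaces, and $e$ kills it by Lemma 1.

Decompose $\Pi$ into irreducible $K$-modules $\sigma$. This writes $a$ as a finite sum of $K$-maps

$$a_\sigma\colon\sigma^*\longrightarrow\Lambda^\bullet\mathfrak p^*\otimes F .$$

By (VZ), $\xi$ has an eigenvalue $\ge\mu$ on $\sigma$. So $\sigma^*$ contains an eigenvector $v\ne0$ with eigenvalue $\le-\mu$. Then $a_\sigma(v)$ is zero or lies in the lowest eigenspace, and in both cases $e\wedge a_\sigma(v)=0$.

Since $e$ is $K$-invariant, $e\wedge a_\sigma$ is a $K$-map. It has a nonzero kernel on the irreducible module $\sigma^*$, so it is zero. ∎

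We now pass to $Y$. As a smooth manifold, $Y=\Gamma\backslash\big(D\times(V_{\mathbb R}/V)^s\big)$. Put

$$F^j=\Lambda^j(V_{\mathbb C}^{\oplus s})^*=R^j\pi_*\mathbb C .$$

Forms on $X$ with values in $F^\bullet$ can be viewed as forms on $Y$ that are translation invariant along the torus. This inclusion of differential graded algebras induces

$$H^k(Y,\mathbb C)=\bigoplus_jH^{k-j}(X,F^j). \tag{3}$$

The decomposition (3) splits the Leray filtration. Fibrewise multiplication by $2$ acts on the $j$-th summand by $2^j$.

**Lemma 5.** *For every $\alpha\in H^k(\overline Y,\mathbb C)$, the restriction $\alpha|_Y$ is represented by an $F^\bullet$-valued $L^2$ harmonic form on $X$.*

*Proof.* Let $P$ be the image of $H^k(\overline Y)\to H^k(Y)$. By [De, 3.2.17] it equals $W_kH^k(Y)$. So it is stable under multiplication by $2$ on the fibres, and is the sum of its intersections with the summands of (3).

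Let $I^j$ be the image of $IH^{k-j}(X^*,F^j)\to H^{k-j}(X,F^j)$. By (Z), it suffices to show that $P\cap H^{k-j}(X,F^j)\subset I^j$.

Consider the projective morphism $h\colon\overline Y\to X^*$. Over $X$ it is the smooth morphism $\pi$. The decomposition theorem [BBD] gives

$$Rh_*\mathbb C\cong\bigoplus_jIC(F^j)[-j]\ \oplus\ \mathcal B,$$

where $IC(F^j)|_X=F^j$ and $\mathcal B$ is supported on $X^*\setminus X$. We may choose this isomorphism to induce the identity on cohomology sheaves over $X$.

Restricting to $X$ gives an isomorphism $\Psi\colon\bigoplus_jH^{k-j}(X,F^j)\to H^k(Y)$ with $P=\Psi(\bigoplus_jI^j)$. It respects the Leray filtration, whose steps are the sums over $j'\le j$, and it is the identity on the graded pieces.

Suppose that $u=\Psi(\sum u_{j'})$, with $u_{j'}\in I^{j'}$, lies in the $j$-th summand of (3). Then $u_{j'}=0$ for $j'>j$. Comparing in the $j$-th graded piece gives $u=u_j\in I^j$. ∎

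## 6. Proofs of the main theorems

### Proof of Theorem C

It suffices to work with complex coefficients. Let $\alpha\in H^*(\overline Y,\mathbb C)$. By Lemma 5 and Proposition 4, $\alpha|_Y$ is represented by $a_0+a_1$, where $a_1$ is a closed $L^2$ form with $e\wedge a_1=0$, and

$$a_0\in(\Lambda^\bullet\mathfrak p^*)^K\otimes(F^\bullet)^G .$$

The first factor is generated by the Chern forms of $\mathbb E$. By the first fundamental theorem of invariant theory for the symplectic group, the second factor is generated by $(F^2)^G$.

Multiplication by $2$ acts on the classes $\theta_{ab}$ by $4$, so they lie in the summand $H^0(X,F^2)=(F^2)^G$ of (3). Restriction to a fibre shows that they form a basis of it. Hence there is $t\in T\otimes\mathbb C$ such that $(\alpha-t)|_Y$ is represented by $a_1$.

Now let $\beta\in H^*(\overline Y,\mathbb C)$ be arbitrary. By Lemma 5, $\beta|_Y$ is represented by a closed $F^\bullet$-valued $L^2$ form $b$. Let $\omega=\pi_*(a_1\wedge b)$ be the fibre integral, a closed form on $X$. It is computed by the $G$-invariant pairings $F^j\otimes F^{2gs-j}\to F^{2gs}\cong\mathbb C$. So $|\omega|\le\text{const}\cdot|a_1||b|$, and $\omega$ is $L^1$.

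By Corollary 3(a), the class $\lambda_g$ on $\overline Y$ is represented by $\pi^*e_c$, which has compact support in $Y$. Using Corollary 3(b), we obtain

$$\int_{\overline Y}(\alpha-t)\,\beta\,\lambda_g=\int_Ya_1\wedge b\wedge\pi^*e_c=\int_X\omega\wedge e_c=\int_X\omega\wedge e=0 .$$

The last equality holds because $e\wedge a_1=0$. Poincaré duality on $\overline Y$ now gives $\lambda_g\alpha=\lambda_gt$. ∎

### Proof of Theorem B

Let $k$ be the ground field. Choose $N\ge3$ and a prime $\ell$, both invertible in $k$.

By [FC, IV.6.7, V.5.8, VI.1.1] and [La, Theorem 2.15], we can choose $\overline Y\to\overline X$ over $\mathbb Z[1/N\ell,\zeta_N]$ with both spaces smooth and projective over this ring. We can also arrange that $\overline X$ maps to a toroidal compactification $\overline{\mathcal A}_g$, compatibly with Hodge bundles. Since $\overline Y$ is regular, the divisor classes $\theta_{ab}$ extend to it.

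Smooth and proper base change gives a ring isomorphism $H^*(\overline Y_k,\mathbb Q_\ell)\cong H^*(\overline Y_{\mathbb C},\mathbb Q_\ell)$. After trivializing Tate twists compatibly, it matches the classes $\lambda_i$ and the extended $\theta_{ab}$. So Theorem C holds in $H^*(\overline Y_k,\mathbb Q_\ell)$.

Let $d$ be the degree of $X_k\to\mathcal A_{g,k}$. For $\gamma\in CH^*(\mathcal X^s)$, let $\widetilde\gamma\in CH^*(\overline Y_k)$ be any extension of its pullback to $Y_k$. The pushforward of $\widetilde\gamma$ to $\overline{\mathcal A}_g$ extends $d\cdot\pi_*\gamma$. Therefore

$$\epsilon(\gamma)=\frac1d\int_{\overline Y_k}\widetilde\gamma\,\lambda_g. \tag{4}$$

Apply Theorem C to the cohomology class of $\widetilde\alpha$. By (4), we get $t'\in R^*(\mathcal X^s)\otimes\mathbb Q_\ell$ with $\epsilon(\alpha\beta)=\epsilon(t'\beta)$ for all $\beta\in CH^*(\mathcal X^s)$. Apply a $\mathbb Q$-linear retraction $\mathbb Q_\ell\to\mathbb Q$ to the coefficients of $t'$. Since $\epsilon$ is rational on $CH^*(\mathcal X^s)$, the resulting class $t$ has the required property.

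Finally, let $\gamma$ be orthogonal to $R^*(\mathcal X^s)$. For any $\alpha$, with $t$ as above, we have $\epsilon(\alpha\gamma)=\epsilon(t\gamma)=0$. So the orthogonal complement of $R^*(\mathcal X^s)$ is the radical of the pairing, which is an ideal. ∎

### Proof of Theorem A

The map $\operatorname{taut}$ is the identity on the subring $R^*(\mathcal A_g)$. Its kernel is the orthogonal complement of that subring, which is an ideal by Theorem B with $s=0$. A projection onto a subring along an ideal is a ring homomorphism. ∎

### Proof of Corollary D

The Torelli map $\mathcal M^{ct}_{g,n}\to\mathcal A_g$ is proper, so $\varphi$ is proper. The Torelli map extends to a morphism from $\overline{\mathcal M}_{g,n}$ to the second Voronoi compactification, compatibly with Hodge bundles (Namikawa, Alexeev; see [CMOP, §1]). For $\beta\in CH^*(\mathcal M^{ct}_{g,n})$, the projection formula therefore gives

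$$\int_{\overline{\mathcal M}_{g,n}}\overline{\varphi^*\gamma\cdot\beta}\ \lambda_g=\epsilon(\gamma\cdot\varphi_*\beta).$$

This is zero by Theorem B. ∎

## 7. Intersections of Hodge generic subvarieties

We return to $\mathbb C$. Identify $R_g$ with $H^*(LG_g,\mathbb Q)$ by $\lambda_i\mapsto c_i(\mathcal S^\vee)$, where $\mathcal S$ is the tautological subbundle. Call a class *effective* if it is a nonnegative combination of Schubert classes. Classes of subvarieties are effective, and products of effective classes are effective. The Poincaré dual basis of the Schubert basis again consists of the Schubert classes.

We use the Ax–Schanuel theorem of Mok, Pila and Tsimerman.

**(AS)** [MPT, Theorem 1.1]. Let $\mathcal W\subset D\times X$ be an irreducible algebraic subvariety. Let $U$ be a component of its intersection with the graph of $D\to X$. If $\dim U>\dim\mathcal W-\dim X$, then the image of $U$ in $X$ lies in a proper weakly special subvariety.

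Using (AS) to obtain intersections of the expected dimension is a known technique; compare [ACZ, ES, GMST].

**Lemma 6.** *Let $Z\subset X$ be a closed irreducible Hodge generic subvariety of dimension $d$. If $P\in R_g$ is a nonzero effective class of degree $d$, then $\int_Z\Omega_P>0$.*

*Proof.* We may assume that $P$ is the class of a Schubert variety $\Sigma$ of codimension $d$. View $D$ as an open subset of $LG_g$. Let $G_u\subset G_{\mathbb C}$ be the compact form containing $K$. Since $\Sigma$ is stable under a Borel subgroup, the Iwasawa decomposition shows that each $G_{\mathbb C}$-translate of $\Sigma$ is a $G_u$-translate.

*Step 1: pointwise positivity.* Average the currents of integration over $\gamma\Sigma$ for $\gamma\in G_u$. The result is the $G_u$-invariant form representing $P$. At $o$ it agrees with $\Omega_P$, because the Chern forms of $\mathcal S^\vee$ and of $\mathbb E$ agree there.

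By the coarea formula, its restriction to a complex $d$-plane $H\subset T_oD$ is the volume form of $H$ multiplied by

$$\int\big|\det\big(H\to T_oD/T_o(\gamma\Sigma)\big)\big|^2\,d\nu(\gamma).$$

Here $\nu$ is a smooth positive measure on the manifold of those $\gamma\in G_u$ for which $o$ is a smooth point of $\gamma\Sigma$.

By $G$-invariance, $\Omega_P$ is therefore nonnegative on every complex $d$-plane tangent to $D$. It is positive on every such plane that is transverse to a $G_{\mathbb C}$-translate of $\Sigma$ at a smooth point. It remains to find one tangent plane of $Z$ with this property.

*Step 2: a transverse translate.* Choose a smooth point $z\in Z$ with Mumford–Tate group $\mathrm{GSp}_{2g}$. A very general point of $Z$ will do. Since $\mathrm{PGSp}_{2g}$ is simple, the only weakly special subvarieties through $z$ are $\{z\}$ and $X$.

Lift a neighbourhood of $z$ in $Z$ to a submanifold $\widetilde Z\subset D$, with $x$ above $z$. Choose $\gamma\in G_{\mathbb C}$ such that $x$ is a smooth point of $\gamma\Sigma$. Let $\mathcal W$ be the product of the component of $\gamma\Sigma\cap D$ through $x$ with $Z$. Then $\dim\mathcal W=\dim X$.

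If $x$ were not isolated in $\widetilde Z\cap\gamma\Sigma$, then (AS) would give a proper weakly special subvariety of positive dimension through $z$. So $x$ is isolated.

An isolated intersection of complex submanifolds of complementary dimensions persists under small perturbations. Hence $\widetilde Z$ meets the smooth locus of $\gamma'\Sigma$ for all $\gamma'$ near $\gamma$. By Sard's theorem, this intersection is transverse for almost all $\gamma'$. ∎

### Proof of Theorem E

It suffices to treat subvarieties of $X$, since we can replace a subvariety of $\mathcal A_g$ by a component of its preimage.

The annihilator of $\lambda_g$ in $R_g$ is $(\lambda_g)$, because $\lambda_g^2=0$ and the square-free monomials form a basis. So Theorem C with $s=0$ defines a map

$$\tau\colon H^*(\overline X,\mathbb Q)\to R_g/(\lambda_g)=R_{g-1},\qquad\lambda_g\alpha=\lambda_g\tau(\alpha).$$

It is a ring homomorphism, since $\lambda_g\alpha\beta=\lambda_g\tau(\alpha)\beta=\lambda_g\tau(\alpha)\tau(\beta)$.

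Let $\iota\colon LG_{g-1}\to LG_g$ be the locus of Lagrangians containing a fixed nonzero vector. Then $\iota_*1=\lambda_g$, and $\iota^*$ is the quotient map $R_g\to R_{g-1}$. So for each Schubert class $Q$ of $LG_{g-1}$, the class $\lambda_gQ=\iota_*Q$ is nonzero and effective.

Let $Z$ be Hodge generic of codimension $c\le m$, and let $Q$ be a Schubert class of $LG_{g-1}$ of degree $m-c$. Corollary 3(c) and Lemma 6 give

$$\int_{\overline X}\lambda_g\,\tau([\overline Z])\,Q=\int_{\overline Z}\lambda_gQ>0 .$$

The case $Z=X$ shows that the functional $Q\mapsto\int_{\overline X}\lambda_gQ$ on $R_{g-1}$ is a positive multiple of integration over $LG_{g-1}$. The general case then shows that every Schubert class of degree $c$ has a strictly positive coefficient in $\tau([\overline Z])$.

Put $c_i=\operatorname{codim}Z_i$. For small rational $\delta>0$, each class $\tau([\overline Z_i])-\delta\lambda_1^{c_i}$ is effective. Since $\tau$ is multiplicative and $\lambda_1$ is ample on $LG_{g-1}$,

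$$\int_{\overline X}\lambda_g\,\lambda_1^{\,m-\sum c_i}\prod_i[\overline Z_i]\ \ge\ \delta^r\int_{\overline X}\lambda_g\lambda_1^m\ >\ 0 .$$

If the $Z_i$ had empty intersection, $\prod_i[\overline Z_i]$ would restrict to zero in $H^*(X)$. The left side would then vanish, because $\lambda_g$ is represented by a form with compact support in $X$. So the intersection is nonempty.

For the last assertion, the image of $\mathcal M_g^{ct}$ in $\mathcal A_g$ is closed, irreducible and Hodge generic. Its codimension is $g(g+1)/2-(3g-3)=m-(2g-3)$. ∎
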